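\documentclass[twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bB}{{\mathbb B}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\hG}{{\widehat G}}
\newcommand{\der}{{\rm der}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\NP}{{\rm NP}}
\newcommand{\HP}{{\rm HP}}
\newcommand{\dd}{{\rm d}}

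\begin{document}

\title{$p$-adic variation of $L$ functions of exponential sums on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a nonconstant rational function of degree $d$ on a curve of genus $g$. Over a finite field, let $\NP(f)$ be the Newton polygon of the $L$ function of the exponential sums of $f$, and let $\HP(f)$ be the Hodge polygon. For every curve and every $f$ over a number field, we prove that $\NP(f\bmod\wp)$ converges, with error $O(1/p)$, as the residue characteristic $p$ grows in a residue class modulo an explicit integer $N$. The limit is given by a Stickelberger formula in the alcove of a reductive group.

We also prove an estimate that is uniform over all curves and all finite fields: if $f$ is a Morse function, or if $f$ is arbitrary and $p\equiv1\bmod N$, then $\NP(f)\leq\HP(f)+C/p$, where $C$ depends only on $g$ and $d$. The curve need not be ordinary.
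\end{abstract}

\maketitle

\section{Introduction}\label{S:1}

Let $X$ be a smooth projective geometrically connected curve of genus $g$. Let $f$ be a rational function on $X$ of degree $d\geq2$, with poles of orders $d_1,\ldots,d_m$, and let $U$ be the complement of the poles. Put
$$n:=2g-2+m+d,\qquad N:=d!\,n!.$$
We call $f$ a {\em Morse function} if the zeros of $\dd f$ on $U$ are simple and $f$ takes distinct values at them.

Suppose that the ground field is $\F_q$, of characteristic $p>d$, and let $\psi$ be a nontrivial additive character of $\F_p$. By a theorem of Weil,
$$L(f;T):=\exp\Big(\sum_{\ell\geq1}\frac{T^\ell}{\ell}
\sum_{x\in U(\F_{q^\ell})}\psi\big(\Tr_{\F_{q^\ell}/\F_p}f(x)\big)\Big)$$
is a polynomial of degree $n$. Its $q$-adic {\em Newton polygon} $\NP(f)$ does not depend on $\psi$ and does not change when $\F_q$ is enlarged. The {\em Hodge polygon} $\HP(f)$ has the slopes $0$ and $1$, each $g+m-1$ times, and the slopes $i/d_j$ for $1\leq j\leq m$ and $0<i<d_j$. We regard polygons as convex functions on $[0,n]$ that vanish at $0$. Kramer-Miller \cite{KM} proved that $\NP(f)\geq\HP(f)$.

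Zhu \cite[Theorem 1.1]{Zhu1} proved Wan's conjecture that $\NP(f\bmod p)$ tends to $\HP(f)$ for all $f\in\Q[x]$ in a Zariski dense open set of monic polynomials of degree $d$. Our first theorem determines the asymptotic behavior for every function on every curve. Its precise form is Theorem \ref{T:3}.

\begin{theorem}\label{T:1}
Let $X$ and $f$ be defined over a number field. There are polygons $P_r$, for $r\in(\Z/N\Z)^*$, and a constant $C$ such that
$$P_r\leq\NP(f\bmod\wp)\leq P_r+C/p$$
for every prime $\wp$ whose residue characteristic $p$ is large and congruent to $r$ modulo $N$. Moreover $P_1=\HP(f)$.
\end{theorem}

The polygons are computed in characteristic zero. We attach to $f$ a connected reductive group $\hG$, a cocharacter $\mu$ whose weights are the Hodge slopes, and cocharacters $\nu_r$ that record the ramification of $f$. Put
\begin{equation}\label{E:formula}
\mu_r:=\big\langle r(\mu-\nu_1)+\nu_r\big\rangle,
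\end{equation}
where $\langle\cdot\rangle$ is reduction into the fundamental alcove of $\hG$. The slopes of $P_r$ are the weights of the average of the periodic sequence $\mu_r,\mu_{r^2},\ldots$. For $f=x^d$ the group is a torus and this is Stickelberger's formula.

In our second theorem the curve, the function and the field vary freely.

\begin{theorem}\label{T:2}
There is a constant $C=C(g,d)$ with the following property. Let $X$ and $f$ be defined over any finite field of characteristic $p>d$. If $f$ is a Morse function, or if $p\equiv1\bmod N$, then
$$\HP(f)\leq\NP(f)\leq\HP(f)+C/p.$$
\end{theorem}

In particular, the open set in Zhu's theorem can be taken to be the set of Morse polynomials. The order $1/p$ is best possible in both theorems, by the exact formula for $x^d+ax$ in \cite[Section 6]{Zhu1}. The example $x^d$ shows that Theorem \ref{T:2} needs some hypothesis.

\begin{remark}
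Zhu's theorem was extended to number fields in \cite{Zhu2}, and to generic rational functions on the projective line by Li and Zhu \cite{LZ}. Blache and F\'erard \cite{BF} determined the open Newton stratum for polynomials. Blache, F\'erard and Zhu \cite{BFZ} found the limits along residue classes for $h(x^a)$ with $h$ a generic Laurent polynomial. Ouyang and Yang \cite{OY} showed that there is no limit over all primes when $f$ has a global permutation polynomial of degree $>1$ as a composition factor. For generic sums in several variables see Ren \cite{Ren}. In higher genus, Kramer-Miller and Upton \cite{KMU} showed that $\NP(f)=\HP(f)$ exactly when $X$ is ordinary and $p\equiv1$ modulo every $d_j$. Theorem \ref{T:2} says that, under its hypotheses, a failure of ordinarity costs only $O(1/p)$.
\end{remark}

Let $X_f$ be the Artin--Schreier cover $y^p-y=f$ of $X$. The quotient of the zeta function of $X_f$ by that of $X$ is the product of the $p-1$ conjugates of $L(f;T)$. Denote its Newton polygon, shrunk by the factor $\frac1{p-1}$ in both directions, by $\frac{\NP(X_f/X)}{p-1}$. This polygon equals $\NP(f)$, which gives the following.

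\begin{corollary}
Under the hypotheses of Theorem \ref{T:2},
$$0\leq\frac{\NP(X_f/X)}{p-1}-\HP(f)\leq\frac Cp.$$
\end{corollary}

\begin{remark}
The proof uses Dwork's deformation theory for the family $sf$, and the differential Galois group of a Fourier transform, as studied by Katz \cite{Katz}. The description of irregular Hodge numbers by the splitting of a bundle on the $s$-line is due to Sabbah and Yu \cite{SY}. The averaging of a Hodge cocharacter is modeled on the group-theoretic Mazur inequality \cite{RR} and on $\mu$-ordinary reduction \cite{Wedhorn}. We do not compute the constants $C$.
\end{remark}

In section \ref{S:2} we compute the Frobenius matrix near $s=\infty$, continue it to $s=0$, and bound it. Section \ref{S:3} constructs $\hG$ and $\mu$, and proves a lemma that takes the place of genericity. In section \ref{S:4} we derive (\ref{E:formula}) by computing a winding number in two ways. The theorems are proved in section \ref{S:5}. Section \ref{S:6} treats $(x^5-x)^2$, whose Newton polygons fail to converge for a reason unrelated to permutation polynomials.

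\section{Dwork theory for the family $sf$}\label{S:2}

In sections \ref{S:2}--\ref{S:4}, $R$ is a finitely generated subring of $\C$, $k\subset\C$ is the algebraic closure of its fraction field, and $(X,f)$ is defined over $k$. We allow $X$ to have several components, all with the same genus and pole orders. Put $e:=d!$ and $s=u^e$.

At a pole of order $d_j$ choose a formal parameter $z$ with $f=z^{-d_j}$. At a zero $x\in U$ of $\dd f$ choose a formal parameter $z$ with $f=c_x-z^{e_x}$. Matrices are indexed by
$$I:=\{(x,a)\mid 0<a<e_x\},$$
and each component of $X$ contributes a {\em block} of $n$ indices. For $r$ prime to $e$, let $c$ and $\nu_r$ be the diagonal matrices with entries $c_x$ and $\{ra/e_x\}$ (the fractional part) at $(x,a)$. Put $\nu:=\nu_1$.

To {\em enlarge} $R$ is to replace it by a bigger finitely generated subring of $k$. We do so finitely many times, often without comment. Thus we assume that $R$ is smooth over $\Z$, that $X$ has a smooth projective model on which $f$ is finite, that the poles and critical points are disjoint sections with parameters $z$ defined over $R$, and that any finite amount of further data is defined over $R$. Since we may invert integers, all residue characteristics of $R$ may be assumed large.

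\subsection{Good bases}

Consider
$$\cH:=\Omega^1(U)[s^{\pm1}]\big/(\dd+s\,\dd f)\cO(U)[s^{\pm1}],
\qquad\nabla:=\partial_s+f.$$
Write $(\alpha)_l=\alpha(\alpha+1)\cdots(\alpha+l-1)$. For a form with expansion $\eta=\sum_{j\geq1}\eta_jz^j\,\dd z/z$ at $x$, put
\begin{equation}\label{E:lambda}
\lambda_{x,a}(\eta):=\sum_{l\geq0}\eta_{a+le_x}\,(a/e_x)_l\,s^{-l}.
\end{equation}
This is the stationary phase expansion. One checks on monomials that $\lambda_{x,a}$ kills the image of $\dd+s\,\dd f$, and that $\lambda_{x,a}\nabla=(\partial_s+c_x-\frac a{e_xs})\lambda_{x,a}$. Let $\omega=(\omega_i)_{i\in I}$ be a basis of $\cH$, written as a column. Put $\nabla\omega=M\omega$ and $S:=(\lambda_j(\omega_i))_{i,j}$. Then $S\exp(cs)s^{-\nu}$ is a formal solution matrix of $\partial_s-M$.

We call $\omega$ a {\em good basis} if each $\omega_i$ is represented in $\Omega^1(U)[1/s]$ by a form supported on the component of $i$, and the following hold.
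\begin{enumerate}
\item[(i)] $S\in\GL_I(k[[1/s]])$ and $\det S$ is constant.
\item[(ii)] There is a solution matrix $s^{-\mu}Y(u)u^J$, where $Y\in\GL_I(k[[u]])$, $Y(0)=1$, $J$ is nilpotent, and $\mu$ is a diagonal matrix whose entries on each block are the Hodge slopes.
\end{enumerate}
Condition (ii) says that in the basis $s^\mu\omega$ the connection has at most a simple pole at $u=0$, with nilpotent residue $J$. This determines $Y$. Uniqueness gives $Y(\zeta u)=\zeta^{e\mu}Y(u)\zeta^{-e\mu}$ when $\zeta^e=1$. Hence
$$Z(s):=s^{-\mu}Y(u)s^\mu$$
is a series in $s$. The entries of $\mu$ lie in $[0,1]$, so all exponents of $s$ in $Z^{\pm1}$ exceed $-1$. Thus $Z\in\GL_I(k[[s]])$.

\begin{lemma}\label{L:good}
A good basis exists.
\end{lemma}
\begin{proof}
We may assume that $X$ is connected. Let $E$ be the polar divisor of $f$ and $D$ its support. Choose a basis of $H^0(\Omega^1(D+E))/k\,\dd f$ adapted to the filtration by the spaces $H^0(\Omega^1(D+\lfloor hE\rfloor))$, $0\leq h\leq1$. Give each element the weight $h$ at which it appears. Next choose $g$ tuples $\xi$ of polar parts along $D$ that represent a basis of $H^1(X,\cO)$. As $H^1(\Omega^1(D))=0$, for each of them there are $\eta,\eta'\in\Omega^1(U)$ such that $\eta-\xi\,\dd f$ and $\eta'-\dd\xi$ have at most simple poles along $D$. Adjoin $\eta+s^{-1}\eta'$, with weight $1$. By Riemann--Roch we now have $n$ forms $\omega_i$, whose weights $\mu_i$ are the Hodge slopes.

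These forms span $\cH$. Indeed, by descending induction on pole orders, any form on $U$ agrees along $D$, modulo $\Omega^1(D+E)$, with $(s^{-1}\dd+\dd f)\xi$ for some tuple $\xi$ over $k[1/s]$. This $\xi$ is a combination of the chosen tuples and the polar part of a function on $U$.

Modulo $1/s$, the $\lambda_{x,a}$ are coordinates on $\Omega^1(U)/\cO(U)\dd f$, which is the cokernel of $\dd f:\cO_X\to\Omega^1(D+E)$. The cohomology sequence of this map shows that the $\omega_i$ reduce to a basis of the cokernel. So $S\in\GL_I(k[[1/s]])$, and $\omega$ is a basis.

The integrals of $\exp(sf)\omega_i$ over a basis of rapid decay cycles form a fundamental solution matrix $\Pi$ \cite{BE}. Let $s\to0$ in a narrow sector. Each cycle consists of a fixed compact chain and of tails on which $f$ runs along a fixed ray. On a tail, a section of $\Omega^1(D+\lfloor hE\rfloor)$ is $O(|f|^{h-1}|\dd f|)$. So its integral is $O(|s|^{-h})$ if $h>0$ and $O(|\log s|)$ if $h=0$. On a tail, the last $g$ forms differ from $s^{-1}(\dd+s\,\dd f)\xi$ by forms with simple poles and coefficients $O(|s|^{-1})$. Hence $s^\mu\Pi=O(|\log s|)$.

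In particular the Laurent polynomial $\Tr M$ has at most a simple pole at $0$. It equals $\Tr c-s^{-1}\Tr\nu+\partial_s\log\det S$, and the last term lies in $s^{-2}k[[1/s]]$. So $\det S$ is constant. As $\Tr\mu=n/2=\Tr\nu$, it follows that $\det(s^\mu\Pi)$ is a nonzero constant times $\exp(s\Tr c)$.

When $s$ turns $e$ times around $0$, each cycle changes by a combination of small loops around the poles, and these loops do not change. So the monodromy in $u$ is unipotent, and $s^\mu\Pi=Y_1(u)u^{J_1}$ with $J_1$ nilpotent and $Y_1$ single valued. By the above, $Y_1$ is holomorphic and invertible at $0$. This gives (ii).
\end{proof}

\subsection{The Frobenius matrix}

Fix a good basis. Let $W$ be the ring of Witt vectors of $\overline\F_p$, with Frobenius $\sigma$. Normalize $\ord p=1$, and let $\pi^{p-1}=-p$ and $\varpi^e=\pi$. A {\em Frobenius pair} consists of homomorphisms $y,\tilde y:R\to W$ and an isomorphism between the fibers of $(X,f)$ at $\tilde y$ and at $\sigma y$. We shall use $\tilde y=\sigma y$, and also $\tilde y=y$ when $(X,f)$ comes from $\Q$. Objects specialized at $y$ keep their names, and those specialized at $\tilde y$ carry a tilde. Let $\tilde x$ be the critical point that corresponds to $\sigma(x)$. Put $\tilde s:=-s^p/p$, so that $\tilde s=\pi$ when $s=\pi$.

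Dwork's series $\Theta(t):=\exp(t+t^p/p)=\sum\kappa_jt^j$ satisfies $\ord\kappa_j\geq-\frac{(2p-1)j}{p^2(p-1)}$; see \cite{DGS}. So it is an analytic unit on the disc $\ord t\geq3/p^2$. The same then holds, on $\ord s\geq 3/p^2$, for
$$\theta_x(s):=\exp(c_xs-\sigma(c_x)\tilde s)
=\Theta(c_xs)\exp\big((\sigma(c_x)-c_x^p)s^p/p\big).$$
Let $\theta$ be the diagonal matrix with entry $\theta_x$ at $(x,a)$. Since $(a/e_x)_l\in l!\,\Z_p$, the series $S$ converges for $|s|>|\pi|$.

Let $\phi$ be a $W$-linear lift of the relative Frobenius $U\to\tilde U$ to the weak completions. Write $\phi^*\tilde f=f^p+pf_1$, and put
$$\Phi(\eta):=\exp(\tilde s\,\phi^*\tilde f-sf)\,\phi^*\eta
=\Theta(-sf)\exp(-s^pf_1)\,\phi^*\eta.$$
This map intertwines $\dd+\tilde s\,\dd\tilde f$ with $\dd+s\,\dd f$. At $s=\pi$ it is the Frobenius map of the twisted Monsky--Washnitzer cohomology $H^\bullet$. For a component defined over $\F_q$, let $\Phi_q$ be the composite of such maps that lifts the $q$-th power Frobenius. The trace formula \cite{ELS} states that, for a suitable $\psi$,
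\begin{equation}\label{E:trace}
L(f;T)=\det(1-Tq\Phi_q^{-1}\mid H^1)\big/\det(1-Tq\Phi_q^{-1}\mid H^0).
\end{equation}
We need the usual reduction of overconvergent forms (compare \cite{Robba}), with a parameter.

\begin{lemma}\label{L:reduce}
Let $\rho>1$, and let $\cA$ be a closed annulus, or a point, on which $\rho|s|>|\pi|$. Modulo the image of $\dd+s\,\dd f$, every analytic relative $1$-form on $\{|f|\leq\rho\}\times\cA$ is a combination of the $\omega_i$ with coefficients in $\cO(\cA)$.
\end{lemma}
\begin{proof}
Near the $j$-th pole, and up to a pole of bounded order, the form is $\sum b_\alpha f^\alpha\dd f$. Here $0\leq\alpha\in\frac1{d_j}\Z$ and $\|b_\alpha\|\rho^\alpha\to0$. The image under $\dd+s\,\dd f$ of
$$\xi_\alpha:=\sum_{0\leq l\leq\alpha}(-1)^l\,l!\binom\alpha l s^{-l-1}f^{\alpha-l}$$
is $f^\alpha\dd f$, up to a pole of bounded order. As $|l!|(\rho|s|)^{-l}$ is bounded, $\xi_\alpha$ has norm $O(\rho^\alpha)$. By Riemann--Roch over $W$, for each $\beta$ there is a function on the integral model of $U$ that equals $f^\beta$ at the $j$-th pole and $0$ at the others, up to poles of bounded order. Its norm on $\{|f|\leq\rho\}$ is $O(\rho^\beta)$. Substitute these functions for the $f^\beta$ in $\sum b_\alpha\xi_\alpha$, and sum over $j$. The result converges, and subtracting its image leaves a form with poles of bounded order. That form is algebraic over $\cO(\cA)$, so it reduces to a combination of the basis $\omega$.
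\end{proof}

So the $\omega_i$ span $H^1$ at $s=\pi$. Since $\deg L=n$ on each component, (\ref{E:trace}) shows that they form a basis and that $H^0=0$.

\begin{proposition}\label{P:Frob}
For each Frobenius pair there is a monomial matrix $A\in\GL_I(W)$, with nonzero entries at the positions $((x,a),(\tilde x,\tilde a))$ where $p\tilde a\equiv a\bmod e_x$, such that the following hold.

a) The matrix
\begin{equation}\label{E:outer}
\Psi(s):=S(s)\,\theta(s)\,s^{-\nu}As^{p\nu}\,\tilde S(\tilde s)^{-1},
\qquad \tfrac3{p^2}\leq\ord s<\tfrac1{p-1},
\end{equation}
continues analytically to the punctured disc $\ord s\geq3/p^2$, $s\neq0$. On $H^1$ we have $\Phi(\tilde\omega)=p\Psi(\pi)^{-1}\omega$.

b) The matrix $B(u):=s^\mu\Psi(s)s^{-p\mu}$ is analytic and invertible on the whole disc $\ord s\geq3/p^2$. With $B_0:=B(0)$ we have $B(u)\equiv Y(u)B_0\bmod u^p$, and near $s=0$
\begin{equation}\label{E:inner}
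\Psi(s)=Z(s)\,s^{-\mu}B_0s^{p\mu}\,\tilde Z(\tilde s)^{-1}.
\end{equation}
\end{proposition}
\begin{proof}
The forms $\Phi(\tilde\omega_i(\tilde s))$ satisfy the hypothesis of Lemma \ref{L:reduce} for $\rho$ close to $1$ and a thin annulus $\cA$ around $|s|=|\pi|$. So $\Phi(\tilde\omega(\tilde s))\equiv F(s)\omega$ with $F$ analytic on $\cA$.

We first compute $F$ at a point $s\in\cA$ with $|s|>|\pi|$. Fix a critical point $x$, and work on a disc $|z|\leq\rho_1$ with $\rho_1<1$ close to $1$. Then $\lambda_{x,a}$ is continuous on this disc, and $\lambda_{\tilde x,\tilde a}$, taken at $\tilde s$, is continuous on $|\tilde z|\leq\rho_1^p$. We have $\phi^*\tilde z=\zeta z^p+ph$ with $\zeta^{e_x}=1$ and $h\in W[[z]]$. For $|t|\leq1$ define $\phi_t$ by $\phi_t^*\tilde z=\zeta z^p+tph$, and define $\Phi_t$ accordingly. Then
$$\partial_t\Phi_t(\eta)=(\dd+s\,\dd f)\big(ph\,\Phi_t(\eta/\dd\tilde z)\big),$$
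so $\lambda_{x,a}\Phi=\lambda_{x,a}\Phi_0$. Now
$$\Phi_0(\tilde z^j\dd\tilde z/\tilde z)
=p\,\zeta^j\theta_x^{-1}\Theta(sz^{e_x})z^{pj}\dd z/z.$$
This is killed by $\lambda_{x,a}$ unless $j\equiv\tilde a\bmod e_x$. Modulo exact forms, the remaining monomials reduce to the one with $j=\tilde a$. Put $\beta:=p\tilde a/e_x$ and $b:=\beta-a/e_x$, an integer in $[0,p-1]$. We obtain
$$\lambda_{x,a}\Phi=p\,\zeta^{\tilde a}\theta_x^{-1}s^{-b}\,
(\beta-b)_b\Big(\sum_{j\geq0}\kappa_j(\beta)_j\Big)\lambda_{\tilde x,\tilde a}.$$
(This is the computation behind the Gross--Koblitz formula; compare \cite{Boyarsky}.) As $\beta\in p\Z_p$, the factor $(\beta-b)_b$ is a unit. The $j$-th term of the sum is the product of the $p$-adic integers $(\beta)_j/j!$ and $j!\kappa_j$. The first is divisible by $p$ for $0<j<p$. The second counts the permutations of $j$ letters whose order divides $p$, so it is divisible by $p$ for $j\geq p$. Hence the sum is a unit.

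Applying all the $\lambda_{x,a}$ to $\Phi(\tilde\omega)\equiv F\omega$ now gives $pF^{-1}=\Psi$ on the outer part of $\cA$, with $A$ as stated. By the identity theorem $\det F$ is a unit on all of $\cA$, so $\Psi$ continues to $\cA$. By (\ref{E:outer}) it satisfies
$$\partial_s\Psi=M\Psi-\Psi\tilde M(\tilde s)\,\partial_s\tilde s.$$

To continue inward we use the transfer theorem (\cite{Christol}, \cite[Chapter V]{DGS}). It concerns a system $u\partial_u-M_1(u)$ with $M_1$ polynomial and $M_1(0)$ nilpotent. If the solutions at a generic point of radius $\rho$ converge on an open disc of radius $\rho$, then the power series part of the solution matrix at $0$ converges for $|u|<\rho$.

At a point $s_0$ with $|s_0|>|\pi|$, the solution $S(s)\exp(c(s-s_0))(s/s_0)^{-\nu}$ converges for $|s-s_0|<|\pi|$. The generic radius of convergence is continuous \cite[Chapter 11]{Kedlaya}, and $p\nmid e$. So the theorem applies with $\rho=|\varpi|$. Thus $Y$ and $\tilde Y$ converge for $|u|<|\varpi|$. They are invertible there, because $\det Y=\exp(s\Tr c)$.

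Choose $\varepsilon$ with $\varepsilon^e=-1/p$. On an annulus just inside $|u|=|\varpi|$, the matrix $\Xi:=Y(u)^{-1}s^\mu\Psi\tilde s^{-\mu}\tilde Y(\varepsilon u^p)$ satisfies $u\partial_u\Xi=J\Xi-p\Xi\tilde J$. The operator on the right is nilpotent, so the Laurent series $\Xi$ is constant. Therefore
$$B(u)=Y(u)\,\Xi\,\tilde Y(\varepsilon u^p)^{-1}\varepsilon^{e\mu},$$
and the remaining assertions follow.
\end{proof}

The position of the entries of $A$ gives
\begin{equation}\label{E:A}
A^{-1}\nu_rA=\nu_{pr}.
\end{equation}

\begin{proposition}\label{P:integral}
Fix $l_0\geq0$. If $p$ is large, then for every Frobenius pair $B_0\in\GL_I(W)$, and, writing $Y=\sum Y_lu^l$,
$$B(\varpi)\equiv\sum_{l\leq l_0}Y_lB_0\varpi^l\bmod\varpi^{l_0+1}W[\varpi].$$
\end{proposition}
\begin{proof}
Consider the circle $\ord s=3/p^2$. There
$$\ord\big((a/e_x)_ls^{-l}\big)\geq\lfloor l/p\rfloor-3l/p^2\geq-3/p.$$
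Also $\det S$ is a unit, $\theta$ has unit entries, and $|\tilde s|>1$. The diagonal entries of $s^\nu,s^{p\nu},s^\mu,s^{p\mu}$ have order between $0$ and $3/p$. So by (\ref{E:outer}) the entries of $B^{\pm1}$ have order at least $-C_1/p$ on this circle, where $C_1$ depends only on the good basis. Write $B=\sum B_lu^l$. Cauchy's estimate gives
$$\ord B_l\geq-\frac{C_1}p-\frac{3l}{ep^2},\qquad\ord B_0^{-1}\geq-\frac{C_1}p.$$
By (\ref{E:outer}) the $B_l$ have entries in the unramified field $W[1/p]$. So for large $p$ the matrices $B_0^{-1}$ and $B_l$, $l<p$, are integral. For $l\geq p$ and large $p$ the estimate gives $\ord(B_l\varpi^l)\geq\frac1{2e}>(l_0+1)\ord\varpi$. Finally $B_l=Y_lB_0$ for $l<p$.
\end{proof}

\section{The Galois group and the Hodge cocharacter}\label{S:3}

Let $G\subset\GL_I$ be the differential Galois group of $\cH$ over $k(s)$, acting on $S\exp(cs)s^{-\nu}$ from the right. It does not depend on $\omega$. The module $\cH$ is the localization of the Fourier transform of the semisimple $D$-module $f_+\cO_U$. So it is semisimple, and $G$ is reductive; see \cite[Chapter 2]{Katz}.

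The group $G$ contains the formal monodromy $\exp(-2\pi i\nu)$ and the exponential torus, which is the smallest torus whose Lie algebra contains $c$ \cite[Chapter 3]{PS}. A finite extension of $k(s)$ that is unramified outside $0$ and $\infty$ is generated by a root of $s$. Hence the formal monodromy generates $G/G^0$. Let $\bS$ be the torus generated by the cocharacters $e\nu_r$, and let $\hG$ be the algebraic group generated by $G$ and $\bS$.

Below, $V$ is a finite direct sum of tensor products of copies of $k^I$ and its dual. A reductive subgroup of $\GL_I$ is the pointwise stabilizer of its invariants in $V$ once $V$ is large enough \cite[Proposition 3.1]{Deligne}.

\begin{proposition}\label{P:group}
The torus $\bS$ normalizes $G$. Hence $\hG=G^0\bS$ is connected and reductive, and $\hG^\der\subset G^0$. Given $V$, after enlarging $R$, the matrix $A$ of every Frobenius pair carries the specialization of $V^{\hG}$ at $\tilde y$ onto its specialization at $y$.
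\end{proposition}
\begin{proof}
By the Galois correspondence, $\tau\in V$ lies in $V^G$ if and only if
\begin{equation}\label{E:inv}
c\tau=0,\quad\text{$\tau$ has integral $\nu$-weights},\quad
\text{$Ss^{-\nu}\tau$ is a Laurent polynomial}.
\end{equation}
By (ii), a Laurent polynomial solution has a pole of bounded order at $0$, and the same bound holds after specialization. So (\ref{E:inv}) is a fixed system of linear equations over $R$. Over $k$ finitely many of them suffice. After enlarging $R$, the specialization $V^G_y$ is therefore described by (\ref{E:inv}) for every $y$. We also arrange that the nonzero Pl\"ucker coordinates of $V^G$ are units of $R$.

Let $\tau\in V^G_{\tilde y}$ and put $\tau':=A(-p)^\nu\tau$. Then $\tau'$ has integral $\nu$-weights. It is killed by the diagonal matrix $A\tilde cA^{-1}=\sigma(c)$, hence also by $c$, and so it is fixed by $\theta$. By (\ref{E:outer}),
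$$S(s)s^{-\nu}\tau'=\Psi(s)\cdot\tilde S(\tilde s)\tilde s^{-\nu}\tau.$$
The left side has finitely many positive powers of $s$. By Proposition \ref{P:Frob} the right side has finitely many negative powers. So $\tau'\in V^G_y$, and comparing dimensions gives
$$A(-p)^\nu V^G_{\tilde y}=V^G_y.$$
The matrix $A$ permutes the Pl\"ucker coordinates up to units. Comparing orders, we see that all nonzero Pl\"ucker coordinates of $V^G$ have the same $\nu$-weight. So $V^G$ is stable under $\nu$, and $AV^G_{\tilde y}=V^G_y$.

By (\ref{E:A}), $V^G_{\tilde y}$ is then stable under $\nu_p$. So is $V^G$, which has the same nonzero Pl\"ucker coordinates. Frobenius pairs $(y,\sigma y)$ exist for all large $p$, so by Dirichlet's theorem $V^G$ is stable under $\bS$. Taking $V$ large, we conclude that $\bS$ normalizes $G$. The last assertion holds because $V^{\hG}$ is the weight zero part of $V^G$ under $\bS$, and $A$ normalizes $\bS$.
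\end{proof}

Choose a maximal torus $\bT$ of $\hG$ that contains $\bS$ and the exponential torus, and a Borel subgroup $\bB\supset\bT$. Let $\Lambda$ be the cocharacter lattice of $\bT$, let $Q\subset\Lambda$ be the coroot lattice, and put $\Lambda_\Q:=\Lambda\otimes\Q$.

The blocks have bases of weight vectors in which $\hG$ becomes a split group over $\Q$ and $\bT$ becomes diagonal. Number these vectors so that the change of basis $g_1$ commutes with $c$ and all $\nu_r$. From now on we use the new coordinates. That is, we replace $S$ by $Sg_1$ and $A$ by $g_1^{-1}A\tilde g_1$. Formulas (\ref{E:outer}) and (\ref{E:A}) are unchanged.

Let $\cN\subset\GL_I$ be the group of matrices that normalize $\hG$ and permute the blocks. By Proposition \ref{P:group}, $A\in\cN(W)$. Every coset $\hG^\der x$ in $\cN$ contains an element that normalizes $\bB$ and $\bT$. Its action on $\Lambda$ is an automorphism $w$ of the based root datum, which depends only on the connected component of $x$. Let $\cN_w$ be the union of the components that give $w$. It is defined over $\Q$, and only finitely many $w$ occur.

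\begin{lemma}\label{L:adapted}
There is a good basis for which $S\in\hG(k[[1/s]])$, $Y\in\hG(k[[u]])$, $J\in{\rm Lie}\,\hG$, and $\mu\in\Lambda_\Q$ is dominant.
\end{lemma}
\begin{proof}
Start from a good basis $\omega$, with Hodge matrix $\mu'$. Take $V$ large, and containing the projectors onto the blocks. For $\tau\in V^{\hG}$ the solution $S\tau$ is a polynomial in $1/s$, and $s^{\mu'}S\tau$ is a polynomial in $u$. Over $k[1/s]$ consider the scheme of invertible matrices $h$ with $h\tau=S\tau$ for all such $\tau$. Over $k[u]$ consider those with $h\tau=s^{\mu'}S\tau$.

Both schemes are $\hG$-torsors, because they have formal sections at all closed points. At $s=\infty$ take $S$. At any other point, embed the Picard--Vessiot field into a field of local solutions, and take the image of $S\exp(cs)s^{-\nu}$. At $u=0$ this image has the form $s^{-\mu'}Y_1u^{J_1}$ with $Y_1\in\GL_I(k[[u]])$. Since $S\tau$ contains no logarithm, $J_1\tau=0$, and $Y_1$ is a section.

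The two torsors glue by $h\mapsto s^{\mu'}h$. They give a $\hG$-bundle on the projective $s$-line with an orbifold point of order $e$ at $0$. Over an algebraically closed field of characteristic zero, a bundle with connected reductive structure group on a projective line with at most two orbifold points reduces to a maximal torus \cite[Variation 2]{MT}. So there are sections $h_\infty$ over $k[1/s]$ and $h_0$ over $k[u]$, and a dominant $\mu\in\frac1e\Lambda$, with
$$s^{\mu'}h_\infty=h_0s^\mu.$$
The splitting type of a vector bundle on the projective $u$-line is unique, so $\mu$ and $\mu'$ have the same eigenvalues on each block. The basis $h_\infty^{-1}\omega$ has the matrix $h_\infty^{-1}S\in\hG(k[[1/s]])$ and the solution $s^{-\mu}h_0^{-1}Y_1u^{J_1}$, where $h_0^{-1}Y_1\in\hG(k[[u]])$. Multiplying this solution on the right by an element of $\hG(k)$ achieves $Y(0)=1$.
\end{proof}

Fix such a basis from now on. The entries of $\theta$ satisfy the equations of the exponential torus, and $s^{-\nu}As^{p\nu}A^{-1}$ is a cocharacter of $\bS$. So by (\ref{E:outer}) and analytic continuation, $\Psi$ and $B$ take their values in $\hG A$.

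\begin{lemma}[Key lemma]\label{L:key}
Let $H$ be a polynomial over $\Q$ in the matrix entries. Suppose that $H(x)\neq0$ for every $x\in\cN_w$ that normalizes $\bB$ and $\bT$. After enlarging $R$, there is a constant $C$ such that
$$0\leq\ord H(B(\varpi))\leq C/p$$
for every Frobenius pair with $A\in\cN_w$.
\end{lemma}
\begin{proof}
Write $H(Y(u)x)=\sum_lH_l(x)u^l$. We claim that the $H_l$ have no common zero $x\in\cN_w(k)$. Suppose that $H(Yx)=0$. The Galois group of $k(u,\log u)$ over $k(s)$ is commutative. So the Galois group of $Yu^J$ over $k(u,\log u)$ contains $\hG^\der$. Hence $H(Yu^Jhu^{-J}x)=0$ for all $h\in\hG^\der(k)$. By Zariski density this holds for all $h\in\hG^\der(k')$, where $k'$ is an algebraic closure of $k((u))(\log u)$. Since $Yu^J\in\hG(k')$, the polynomial $H$ vanishes on the coset $\hG^\der(k')Yx$. This coset contains an element that normalizes $\bB$ and $\bT$, a contradiction.

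By the Nullstellensatz there is an identity $\sum_{l\leq l_0}H_l'H_l=1$ of regular functions on $\cN_w$. Enlarge $R$ so that it is defined over $R$. We have $B_0\in\cN_w\cap\GL_I(W)$ by Proposition \ref{P:integral}. So the $H_l(B_0)$, $l\leq l_0$, lie in $W$, and one of them is a unit. Let $l_1$ be the least index of a unit. The earlier coefficients are divisible by $p$. Proposition \ref{P:integral} now gives $\ord H(B(\varpi))=l_1\ord\varpi\leq\frac{l_0}{e(p-1)}$.
\end{proof}

\section{A Stickelberger formula in the alcove}\label{S:4}

In this section we determine how Frobenius moves $\mu$. For $\xi,\xi'\in\Lambda_\Q$ write $\xi\sim\xi'$ if $\xi'$ is congruent modulo $Q$ to a Weyl conjugate of $\xi$. This relation is preserved by multiplication by integers. It is also preserved by translation by $\Lambda$, because the Weyl group acts trivially on $\Lambda/Q$. The class of $\xi$ contains exactly one point $\langle\xi\rangle$ of the {\em fundamental alcove}, the set on which all positive roots take values in $[0,1]$.

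The roots are differences of weights of $k^I$, and the entries of $\mu$ lie in $[0,1]$. So $\mu$ lies in the alcove. For an integer $r$ prime to $e$ we have $\nu_r-r\nu\in\Lambda$, and we define
$$\mu_r:=\langle r\mu+(\nu_r-r\nu)\rangle,$$
as in (\ref{E:formula}). Note that $\mu_1=\mu$.

\begin{proposition}\label{P:alcove}
If a Frobenius pair has $A\in\cN_w$, then $w^{-i}\mu=\mu_{p^i}$ for all $i\geq0$. Moreover $\mu-\nu\in Q\otimes\Q$, and $\mu_r$ depends only on $r$ modulo $N$.
\end{proposition}
\begin{proof}
We attach a degree in $\Lambda/Q$ to every analytic map $h$ from a closed annulus over $\C_p$ to $\hG$. Choose a central extension $G'$ of $\hG$ by a torus, such that $G'$ has simply connected derived group. Line bundles on the annulus are trivial, so $h$ lifts to a map $h'$ into $G'$. For a character $\chi$ of $G'$, the unit $\chi(h')$ has a single dominant monomial. Its exponent depends additively on $\chi$. This defines an element of the dual of the character group of $G'$, that is, a cocharacter of $G'$ modulo coroots. Its image in $\Lambda/Q$ does not depend on the lift. We call it $\deg h$.

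The degree is additive in $h$ and can be computed on any circle $|s|=\rho$ in the annulus. It vanishes if $h$ extends to the closed disc inside that circle, or to the closed disc outside it including $\infty$. For $\xi\in\Lambda$ the degree of $s^\xi$ is $\xi$.

We compute $\deg(\Psi A^{-1})$ twice. On the circle $\ord s=3/p^2$ use (\ref{E:outer}). The factors $S(s)$ and $A\tilde S(\tilde s)^{-1}A^{-1}$ extend outward, and $\theta$ extends inward. So the degree is $pA\nu A^{-1}-\nu$.

On a small circle use (\ref{E:inner}). The factors $Z$ and $A\tilde Z^{-1}A^{-1}$ extend inward, and $B_0A^{-1}\in\hG$. So the degree is that of $s^{-\mu}s^{p\mu'}$, where $\mu':=B_0\mu B_0^{-1}$ is conjugate to $w\mu$ under $\hG$. This product is a function of $s$. Hence, for a primitive $e$-th root of unity $\zeta$,
$$\zeta^{ep\mu'}=\zeta^{e\mu}=:\gamma.$$
Let $G_\gamma$ be the connected centralizer of $\gamma$ in $\hG$. It contains $\bT$ and the image of $e\mu'$. So $\mu'=h\mu''h^{-1}$ with $h\in G_\gamma(\C_p)$ and $\mu''\in\Lambda_\Q$, and $\mu''$ is a Weyl conjugate of $w\mu$. We have
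$$s^{-\mu}s^{p\mu'}=(s^{-\mu}hs^\mu)\,s^{p\mu''-\mu}\,h^{-1}.$$
The map $h\mapsto\deg(s^{-\mu}hs^\mu)$ is a homomorphism $G_\gamma(\C_p)\to\Lambda/Q$. It is zero, because its source is generated by divisible subgroups and its target is finitely generated. So the degree is $p\mu''-\mu$.

Comparing the two results gives $\mu\sim p\,w\mu+(\nu-pA\nu A^{-1})$. For a cocharacter $\xi$ of $\bS$, the cocharacters $w^{-1}\xi$ and $A^{-1}\xi A$ are Weyl conjugate, hence congruent modulo $Q$. Applying $w^{-1}$ and using (\ref{E:A}), we get
\begin{equation}\label{E:step}
w^{-1}\mu\sim p\mu+(\nu_p-p\nu).
\end{equation}
If $w^{-i}\mu\sim p^i\mu+(\nu_{p^i}-p^i\nu)$, then in the same way
$$w^{-i-1}\mu\sim p^iw^{-1}\mu+(\nu_{p^{i+1}}-p^i\nu_p)
\sim p^{i+1}\mu+(\nu_{p^{i+1}}-p^{i+1}\nu).$$
Since $w$ preserves the alcove, the first assertion follows by induction.

By (\ref{E:step}), $p(\mu-\nu)\equiv w^{-1}\mu-\nu_p$ modulo $Q\otimes\Q$. Such a relation holds for every large $p$, and the right side takes finitely many values. So $\mu-\nu\in Q\otimes\Q$, and $e(\mu-\nu)$ is a torsion element of $\Lambda/Q$. The torsion subgroup is the fundamental group of $\hG^\der$. Each simple factor of $\hG^\der$ acts nontrivially on some block, so it has rank less than $n$, and the center of its simply connected cover has order at most $n$. Hence $n!$ kills the torsion, and $N(\mu-\nu)\in Q$.
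\end{proof}

\section{Limiting Newton polygons}\label{S:5}

By Proposition \ref{P:Frob},
\begin{equation}\label{E:value}
\pi^\mu\,\Psi(\pi)\,\pi^{-\mu}=B(\varpi)\,t^{e\mu},
\qquad t:=\varpi^{p-1},\quad\ord t=1/e.
\end{equation}

Let $(X_0,f)$ be a pair as in section \ref{S:1} over a number field $K\subset\C$. Let $X$ be the disjoint union of its conjugates over $\overline\Q$, so that $(X,f)$ comes from $\Q$. Apply the previous sections to $X$, and let $V_0\subset k^I$ be the block of $X_0$. For $r\in(\Z/N\Z)^*$ of order $o$, put
$$\bar\mu_r:=\frac1o\sum_{i=1}^o\mu_{r^i}.$$
Let $P_r$ be the polygon whose slopes are the eigenvalues of $\bar\mu_r$ on $V_0$. Then $P_1=\HP(f)$, so the next theorem contains Theorem \ref{T:1}.

\begin{theorem}\label{T:3}
a) There is a constant $C$ such that $P_r\leq\NP(f\bmod\wp)\leq P_r+C/p$ for every prime $\wp$ of $K$ with $p$ large and $p\equiv r\bmod N$.

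b) The limit of $\NP(f\bmod\wp)$ over all $\wp$ exists if and only if $\mu_r$ and $\mu$ agree on $V_0$ for all $r\in(\Z/N\Z)^*$. In that case the limit is $\HP(f)$.
\end{theorem}
\begin{proof}
a) Fix a multiple $b$ of $[K:\Q]!$ and of the order of $\cN/\cN^0$. For large $p$, the prime $\wp$ comes from some $y:R\to W$, and $(y,y)$ is a Frobenius pair. Let $A\in\cN_w$. By Proposition \ref{P:alcove}, $\sum_{i=1}^bw^i\mu=b\bar\mu_r$. Treating $t$ as a variable for the moment, define polynomials $H_{j,l}$ on $\cN_w$ by
$$\Tr\big((xt^{e\mu})^b\mid{\textstyle\bigwedge^j}V_0\big)=\sum_lH_{j,l}(x)\,t^l.$$
They are given by polynomials with integer coefficients in the entries of $x$. By (\ref{E:trace}) and (\ref{E:value}), the value of this trace at $x=B(\varpi)$ and $t=\varpi^{p-1}$ is, up to sign, the $j$-th coefficient of the $L$ function over $\F_{p^b}$.

We have
$$(xt^{e\mu})^b=\Big(\prod_{i=1}^bx^it^{e\mu}x^{-i}\Big)x^b,$$
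and $x^i\mu x^{-i}$ is conjugate under $\hG$ to the dominant cocharacter $w^i\mu$. Take an irreducible $\hG$-summand of $\bigwedge^jV_0$, with lowest weight $\chi$. On it the $i$-th factor is divisible by $t^{e\chi(w^i\mu)}$, so the product is divisible by $t^{eb\chi(\bar\mu_r)}$. The number $\chi(\bar\mu_r)$ is an eigenvalue of $\bar\mu_r$ on $\bigwedge^jV_0$, so it is at least $P_r(j)$. Hence $H_{j,l}$ vanishes on $\cN_w$ for $l<ebP_r(j)$. Since $B(\varpi)$ is integral, $\NP\geq P_r$.

Now let $j$ be the abscissa of a vertex of $P_r$, and put $H:=H_{j,ebP_r(j)}$. Suppose that $x$ normalizes $\bB$ and $\bT$. Then $(xt^{e\mu})^b=t^{eb\bar\mu_r}x^b$, and $x^b$ commutes with $\bar\mu_r$. The lowest eigenspace of $\bar\mu_r$ on $\bigwedge^jV_0$ is a line, and $H(x)$ is the scalar by which $x^b$ acts on it. So $H(x)\neq0$.

By Lemma \ref{L:key}, $\ord H(B(\varpi))\leq C/p$. For large $p$ this is less than $\ord t$, so the terms with larger $l$ cannot cancel this one. Hence $\NP(j)\leq P_r(j)+C/p$. By convexity the bound holds between the vertices too. There are finitely many $w$ and $j$, so one constant serves for all.

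b) By a) and Dirichlet's theorem, the limit exists if and only if $P_r=P_1$ for all $r$. This holds if every $\mu_r$ agrees with $\mu$ on $V_0$. Conversely, every $\mu_{r^i}$ has the Hodge slopes as its eigenvalues on $V_0$, because it is conjugate to $\mu$ under $\cN$. So these diagonal matrices on $V_0$ all have the same Euclidean norm. If $P_r=P_1$, their average has that norm too, which forces them to be equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
The lower bound is Kramer-Miller's theorem \cite{KM}. All pairs $(X,f)$ of genus $g$ and degree $d$ occur as geometric fibers of one family over a scheme of finite type over $\Z$, a subscheme of a Hilbert scheme. By noetherian induction it suffices to prove the upper bound on a dense open subset of each integral affine subscheme $\Spec R_0$ of the base. If $R_0$ has positive characteristic this is trivial, since $\NP\leq n$.

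Otherwise embed $R_0$ in $\C$, and enlarge it to a ring $R$ as in the previous sections. The image of $\Spec R$ contains a dense open subset of $\Spec R_0$. We may assume that the nonzero differences of critical values are units. Then a fiber is Morse only if the generic fiber is. By smoothness, an $\overline\F_p$-point of $R$ lifts to $y:R\to W(\F_q)$ for some $q=p^a$. We use the Frobenius pair $(y,\sigma y)$, with $A\in\cN_w$.

We claim that $w\mu=\mu$. If $p\equiv1\bmod N$, this follows from Proposition \ref{P:alcove}. If $f$ is Morse, then all $e_x=2$ and $\tilde x$ is the section $x$, so the matrix of Proposition \ref{P:Frob} is diagonal. The change of basis $g_1$ is diagonal too, because it commutes with $c$, whose entries are distinct. So $A$ centralizes $\bT$, and $w=1$.

Extend $\sigma$ to $W[\varpi]$ by $\sigma(\varpi)=\varpi$. Let $j$ be the abscissa of a vertex of $\HP(f)$, and put
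$$D:=t^{-e\HP(j)}{\textstyle\bigwedge^j}\big(B(\varpi)t^{e\mu}\big).$$
By (\ref{E:trace}) and (\ref{E:value}), the $j$-th coefficient of $L(f;T)$ is
$$\pm t^{ae\HP(j)}\Tr\big(D\,\sigma(D)\cdots\sigma^{a-1}(D)\big).$$
List first the basis vector of $\bigwedge^jk^I$ that belongs to the $j$ smallest entries of $\mu$. Then $D$ is integral, and all its columns but the first are divisible by $t$. Its first entry is $H(B(\varpi))$, where $H$ is the corresponding principal minor.

If $x\in\cN_w$ normalizes $\bB$ and $\bT$, then $x$ commutes with $\mu$, so $H(x)\neq0$. By Lemma \ref{L:key}, $\delta:=\ord D_{11}\leq C/p$, and we may assume that $C/p<\frac1{2e}$. Conjugate $D$ by the $\sigma$-invariant matrix ${\rm diag}(1,t^{1/2},\ldots,t^{1/2})$. All entries other than $D_{11}$ then have order at least $\frac1{2e}$. So the trace above has order exactly $a\delta$, however large $a$ is. Thus $\NP(j)\leq\HP(j)+C/p$, and convexity finishes the proof.
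\end{proof}

\section{Newton polygons for $(x^5-x)^2$}\label{S:6}

Wan conjectured that for monic $f\in\Q[x]$ the limit over all primes fails to exist only if $f$ has a global permutation polynomial of degree $>1$ as a composition factor; see \cite[Conjecture 1.1]{OY}. By Fried's theorem, recalled in \cite{OY}, such factors are composed of linear polynomials and of powers or Dickson polynomials of odd degree. Formula (\ref{E:formula}) reveals another obstruction.

\begin{proposition}
Let $f=(x^5-x)^2$. No composition factor of $f$ is linearly equivalent to a power or a Dickson polynomial of degree at least $3$. Nevertheless $\NP(f\bmod p)$ has no limit as $p\to\infty$.
\end{proposition}
\begin{proof}
Powers and Dickson polynomials have at most two finite critical values, while $f$ has three. In characteristic zero, a decomposition of a polynomial into factors of given degrees is unique up to linear maps. So the quintic factors of $f$ are $x^5-x$ and $x(x^2-1)^2$, which have four and three finite critical values. This proves the first claim.

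All critical points of $f$ are simple, so every $\nu_r$ is the scalar $\frac12$. The forms $x^j\dd x/x$, $1\leq j\leq9$, are a good basis with weights $j/10$. Those with $j$ odd span the direct summand $\cH^-$ on which $x\mapsto-x$ acts by $-1$.

Let $\iota(x)=ix$, so that $f\circ\iota=-f$. The Poincar\'e pairing between the modules of $f$ and $-f$ gives a nondegenerate horizontal form $\langle\eta,\iota^*\eta'\rangle$ on $\cH^-$. It is symmetric, because the cup product is skew and $(\iota^*)^2=-1$ on $\cH^-$. The class $\eta=\dd(x^5-x)$ satisfies $\nabla\eta=-\eta/(2s)$. The line it spans is not isotropic, because the exponent $\frac12$ at $s=0$ occurs only once modulo $\Z$.

The orthogonal complement of this line gives a homomorphism $\hG^\der\to{\rm SO}_4$, under which $\mu-\nu$ has the weights $\pm\frac25,\pm\frac15$. The simply connected cover $G^{\rm sc}$ of $\hG^\der$ therefore maps to ${\rm Spin}_4={\rm SL}_2\times{\rm SL}_2$, and on one factor $\mu-\nu$ has the weights $\pm\frac1{10}$.

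If $\mu_r=\mu$, then $r(\mu-\nu)\sim\mu-\nu$. So $\exp(2\pi i(\mu-\nu))$ is conjugate in $G^{\rm sc}$ to its $r$-th power. This forces $r\equiv\pm1\bmod10$. Hence $\mu_r\neq\mu$ for $r\equiv\pm3\bmod10$, and Theorem \ref{T:3} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} R. Blache and \'E. F\'erard, Newton stratification for polynomials: the open stratum, {\em J. Number Theory} 123 (2007).

\bibitem{BFZ} R. Blache, \'E. F\'erard and H. J. Zhu, Hodge--Stickelberger polygons for $L$-functions of exponential sums of $P(x^s)$, {\em Math. Res. Lett.} 15 (2008).

\bibitem{BE} S. Bloch and H. Esnault, Homology for irregular connections, {\em J. Th\'eor. Nombres Bordeaux} 16 (2004).

\bibitem{Boyarsky} M. Boyarsky, $p$-adic gamma functions and Dwork cohomology, {\em Trans. Amer. Math. Soc.} 257 (1980).

\bibitem{Christol} G. Christol, Un th\'eor\`eme de transfert pour les disques singuliers r\'eguliers, {\em Ast\'erisque} 119--120 (1984).

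\bibitem{Deligne} P. Deligne, Hodge cycles on abelian varieties, in Lecture Notes in Math. 900, Springer, 1982.

\bibitem{DGS} B. Dwork, G. Gerotto and F. Sullivan, {\em An introduction to $G$-functions}, Ann. of Math. Studies 133, 1994.

\bibitem{ELS} J.-Y. \'Etesse and B. Le Stum, Fonctions $L$ associ\'ees aux $F$-isocristaux surconvergents I, {\em Math. Ann.} 296 (1993).

\bibitem{Katz} N. Katz, {\em Exponential sums and differential equations}, Ann. of Math. Studies 124, 1990.

\bibitem{Kedlaya} K. Kedlaya, {\em $p$-adic differential equations}, Cambridge University Press, 2010.

\bibitem{KM} J. Kramer-Miller, $p$-adic estimates of exponential sums on curves, {\em Algebra Number Theory} 15 (2021).

\bibitem{KMU} J. Kramer-Miller and J. Upton, Newton polygons of sums on curves I: local-to-global theorems, arXiv:2110.08656.

\bibitem{LZ} H. Li and H. J. Zhu, Zeta functions of totally ramified $p$-covers of the projective line, arXiv:math/0312423.

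\bibitem{MT} J. Martens and M. Thaddeus, Variations on a theme of Grothendieck, {\em Compos. Math.} 152 (2016); arXiv:1210.8161.

\bibitem{OY} Y. Ouyang and J. Yang, On a conjecture of Wan about limiting Newton polygons, arXiv:1510.07772.

\bibitem{PS} M. van der Put and M. Singer, {\em Galois theory of linear differential equations}, Springer, 2003.

\bibitem{RR} M. Rapoport and M. Richartz, On the classification and specialization of $F$-isocrystals with additional structure, {\em Compos. Math.} 103 (1996).

\bibitem{Ren} R. Ren, Asymptotic low slopes of toric exponential sums, arXiv:2610.25789.

\bibitem{Robba} P. Robba, Index of $p$-adic differential operators III. Application to twisted exponential sums, {\em Ast\'erisque} 119--120 (1984).

\bibitem{SY} C. Sabbah and J.-D. Yu, On the irregular Hodge filtration of exponentially twisted mixed Hodge modules, arXiv:1406.1339.

\bibitem{Wedhorn} T. Wedhorn, Ordinariness in good reductions of Shimura varieties of PEL-type, {\em Ann. Sci. \'Ecole Norm. Sup.} 32 (1999).

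\bibitem{Zhu1} H. J. Zhu, $p$-adic variation of $L$ functions of one variable exponential sums, I, {\em Amer. J. Math.} 125 (2003); arXiv:math/0111194.

\bibitem{Zhu2} H. J. Zhu, Asymptotic variation of $L$ functions of one-variable exponential sums, arXiv:math/0206284.

\end{thebibliography}

\end{document}
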